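\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{indentfirst}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\newcommand{\vac}{\mathbf{1}}
\newcommand{\Qed}{\quad \square}
\newcommand{\tpi}{2\pi i}
\newcommand{\half}{\frac{1}{2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title{Convergence of Jacobi $n$-point functions and applications}
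\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that, for a finitely generated module of a finitely strongly generated vertex operator algebra, all Jacobi $n$-point functions converge and have no poles in $(z,\tau)$ on the domain where the partition function converges. We compute this domain for the algebra itself, and show that finite strong generation cannot be weakened to finite generation. The proofs rest on a polynomial bound for the eigenvalues of modes. In the unitary case we sharpen it to the optimal energy bound, and deduce that every finitely strongly generated simple unitary vertex operator algebra is strongly local.
\end{abstract}

\section{Introduction}\label{Sec:Intro}

Zhu \cite{Zhu} proved the convergence of elliptic $n$-point functions of a $C_2$-cofinite Vertex Operator Algebra (VOA) in two steps. Reduction formulas lead from $n$-point functions to $1$-point functions, and $C_2$-cofiniteness provides differential equations for the latter. For Jacobi $n$-point functions, which depend on a further variable $z\in\C$, the coefficients in the reduction formulas have poles in $z$. Bringmann, Krauel, and Tuite showed that these poles cancel. Their main theorem \cite[Theorem 1.1]{BKT} says that the $n$-point functions have no poles in $\C\times\HH$ provided that the $(n-1)$-point functions have none. This leaves the start of the recursion open. Indeed, the convergence of the Jacobi $1$-point function of an arbitrary vector is listed as unknown in \cite[Section 5.1]{BKT}, even for strongly regular VOAs. The aim of this paper is to show that the partition (or $0$-point) function alone controls all $n$-point functions.

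Let $V$ be a VOA of CFT-type and $J\in V_1$, with $J(0)$ semisimple on $V$. For a module $M$, let $\D_M\subseteq\C\times\HH$ be the interior of the set where the partition function $\tr_M\zeta^{J(0)}q^{L(0)}$ converges absolutely. Here $\zeta:=e^{\tpi z}$ and $q:=e^{\tpi\tau}$. The remaining definitions are given in Section \ref{Sec:Def}, and in Section \ref{Sec:Conv} we prove our main result.

\begin{theorem}\label{thm:main}
Let $V$ be finitely strongly generated and let $M$ be a finitely generated weight module. Then every Jacobi $n$-point function $Z_M^J((v^1,x_1),\dots,(v^n,x_n);z,\tau)$ converges absolutely and locally uniformly for
\begin{equation}\label{eq:chamber}
(z,\tau)\in\D_M,\qquad \re x_1>\dots>\re x_n>\re x_1-2\pi\im\tau .
\end{equation}
It extends meromorphically to $\C^n\times\D_M$, with poles at most along $x_j-x_k\in\tpi(\Z\tau+\Z)$ for $j\ne k$. In particular, every $1$-point function is holomorphic on $\D_M$.
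\end{theorem}

No rationality, unitarity, or condition on the associated variety is needed, and $L(0)$ need not be bounded below on $M$. The theorem extends to superalgebras and to VOAs which are not of CFT-type (see Remark \ref{rem:general}). Instead of differential equations, we use a norm on the states of energy at most $N$ in which every mode of $v$ has size $O((N\log N)^{\wt(v)})$.

In Section \ref{Sec:Domain} we find $\D_V$. Let $R_V:=V/C_2(V)$ be Zhu's commutative algebra, graded by weight and by charge, the eigenvalue of $J(0)$.

\begin{theorem}\label{thm:domain}
Let $V$ be finitely strongly generated. Then $\D_V$ is the set of $(z,\tau)\in\C\times\HH$ such that $\im(k\tau+\alpha z)>0$ whenever $R_V$ has a non-nilpotent element of weight $k>0$ and charge $\alpha$. Moreover, the following are equivalent:
\begin{enumerate}[label=\normalfont(\roman*),itemsep=0pt]
\item $\D_V=\C\times\HH$;
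\item every homogeneous element of $R_V$ of nonzero charge is nilpotent;
\item the conclusions of Theorem \ref{thm:main} hold on all of $\C\times\HH$ for every finitely generated ordinary module.
\end{enumerate}
\end{theorem}

Condition (ii) holds if $V$ is $C_2$-cofinite, which covers the question from \cite{BKT}. It also holds if $J=0$. Thus Zhu's convergence theorem is true for every finitely strongly generated VOA. One would like to have Theorem \ref{thm:main} for all VOAs, but this is false.

\begin{theorem}\label{thm:counter}
There is a VOA $V$ of CFT-type, generated by four vectors of weight $2$, such that $\D_V=\C\times\HH$ while some $1$-point function on $V$ diverges at every point of $\C\times\HH$.
\end{theorem}

The finite generation of $M$ cannot be omitted either. For unitary modules, however, it can. This comes from the following optimal form of our estimate, proved in Section \ref{Sec:Unitary}, where $o(v)$ denotes the zero mode of $v$.

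\begin{theorem}\label{thm:unitary}
Let $V$ be a finitely strongly generated simple unitary VOA.
\begin{enumerate}[label=\normalfont(\roman*),itemsep=0pt]
\item For $v\in V_d$ with $d\ge2$ there is a constant $C_v$ such that, on every unitary ordinary module,
\[
\|o(v)\psi\|\le C_v\,\big\|(1+L(0))^{d-1}\psi\big\| .
\]
\item If $M$ is any unitary ordinary module for which $\tr_Mq^{L(0)}$ converges on $\HH$, then $\D_M=\C\times\HH$ and the conclusions of Theorem \ref{thm:main} hold.
\end{enumerate}
\end{theorem}

Carpi, Tanimoto, and Weiner \cite{CTW} showed that the exponent $d-1$ cannot be lowered for any nonzero primary field, proved (i) for the generating field of the $\mathcal W_3$-algebra, and showed that such bounds imply strong locality. We thus obtain the conjecture \cite[Conjecture 8.18]{CKLW} for finitely strongly generated VOAs (Corollary \ref{cor:local}). We do not know whether Theorem \ref{thm:main} holds for all simple VOAs, or for all unitary ones.

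We close with a comparison to earlier work. Zhu's method was extended to orbifolds in \cite{DLM} and to quasi-lisse VOAs in \cite{AK} (see also \cite{SYZ}). Jacobi trace functions are treated in \cite{KM1,KM2} for strongly regular VOAs, in \cite{HE} for $C_2$-cofinite supersymmetric vertex algebras, and by Arakawa, van Ekeren, and Li \cite{AvEL} for stably quasi-lisse vertex algebras. The finiteness conditions in these papers also lead to modular properties, which we do not discuss. Without such conditions, the closest result is due to Hou, Li, and Zhu \cite{HLZ}. They prove the case $z=0$ of Theorem \ref{thm:main} for affine VOAs and modules generated by a finite-dimensional top space, by means of explicit formulas. The spanning sets and the filtration used below are familiar from \cite{KL,GN,Li2}; what we add is control of the coefficients. On the unitary side, strongly rational VOAs are shown to give conformal nets in \cite{OAI}, energy bounds for extensions are proved in \cite{CT}, and conditions equivalent to strong locality are given in \cite{HT}.

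\section{Jacobi $n$-point functions}\label{Sec:Def}

\subsection{Basic definitions}

We refer to \cite{LL} for background. Throughout, $V=\C\vac\oplus\bigoplus_{k\ge1}V_k$ is a VOA of CFT-type, $Y(v,x)=\sum_{n\in\Z}v(n)x^{-n-1}$, and $V_{\le d}:=\bigoplus_{k\le d}V_k$. A vector $v$ is \emph{homogeneous} if it is an eigenvector of $L(0)$ and $J(0)$, with eigenvalues $\wt(v)$ and $\alpha(v)$. We put $o_k(v):=v(k+\wt(v)-1)$, so that $o(v)=o_0(v)$.

Finite strong generation is equivalent to Li's $C_1$-cofiniteness \cite{KL,Li1}, and we use it in the following form.
\begin{equation}\label{eq:C1}
\begin{minipage}{0.85\textwidth}
There is an $n_0\ge2$ such that every homogeneous $v$ with $\wt(v)>n_0$ is a sum of vectors $L(-1)a$ and $a(-1)b$, with $a,b$ homogeneous of positive weight.
\end{minipage}
\end{equation}
We fix a homogeneous basis $S$ of $V_1\oplus\dots\oplus V_{n_0}$.

A \emph{weight module} is a weak module $M=\bigoplus_{\mu=(h,r)\in\C^2}M_\mu$, where $M_\mu$ is the simultaneous generalized eigenspace of $L(0)$ and $J(0)$ for the eigenvalues $h$ and $r$, and $\dim M_\mu<\infty$. Ordinary modules are weight modules. We write $|\mu|:=|h|+|r|$ and $q^h\zeta^r:=e^{\tpi(h\tau+rz)}$. Thus $\D_M$ is the interior of the set where $\sum_\mu\dim M_\mu\,|q^h\zeta^r|<\infty$.

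As in \cite{BKT}, the Jacobi $n$-point function is
\[
Z_M^J\left((v^1,x_1),\dots,(v^n,x_n);z,\tau\right):=\tr_M Y\big(e^{x_1L(0)}v^1,e^{x_1}\big)\cdots Y\big(e^{x_nL(0)}v^n,e^{x_n}\big)\zeta^{J(0)}q^{L(0)} .
\]
The nilpotent parts of $L(0)$ and $J(0)$ commute with all modes, so they do not affect the trace. For homogeneous $v^j$ the function therefore vanishes unless $\sum_j\alpha(v^j)=0$, and in that case it is the series
\begin{equation}\label{eq:series}
\sum_{\mu}\ \sum_{k_1+\dots+k_n=0}\tr_{M_\mu}\left(o_{k_1}(v^1)\cdots o_{k_n}(v^n)\right)e^{-k_1x_1-\dots-k_nx_n}q^h\zeta^r .
\end{equation}
Absolute convergence always refers to this multiple series.

\subsection{Some mode identities}\label{subsec:modes}

Fix $(z_0,\tau_0)\in\C\times\HH$ and a weight module $M$. The \emph{energy} of $M_\mu$ is
\[
E(\mu):=\frac{\im(h\tau_0+rz_0)}{\im\tau_0}+E_0,
\]
for a real constant $E_0$, and $M_{\le N}$ is the sum of the $M_\mu$ with $E(\mu)\le N$. We assume that
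\begin{equation}\label{eq:finite}
\dim M_{\le N}<\infty\quad\text{for all }N,
\end{equation}
and choose $E_0$ so that all energies are nonnegative. Note that \eqref{eq:finite} holds if $(z_0,\tau_0)\in\D_M$. It also holds for $(z_0,\tau_0)=(0,i)$ if $M$ is ordinary and finitely generated.

For homogeneous $v$, set $\sigma(v):=\im(\alpha(v)z_0)/\im\tau_0$ and
\[
v_t:=o_{t+\sigma(v)}(v),\qquad t\in\Z-\sigma(v).
\]
The mode $v_t$ lowers the energy by $t$, and sums over $t$ always run through the appropriate coset of $\Z$. For homogeneous $a$ and $b$ we have
\begin{align}
(L(-1)a)_t&=-(t+\wt(a)+\sigma(a))\,a_t,\label{eq:der}\\
[a_s,b_t]&=\sum_{j\ge0}\binom{s+\wt(a)+\sigma(a)-1}{j}(a(j)b)_{s+t},\label{eq:comm}\\
(a(-1)b)_t&=\sum_{s<0}a_sb_{t-s}+\sum_{s\ge0}b_{t-s}a_s-\sum_{j\ge0}\binom{p_a}{j+1}(a(j)b)_t,\label{eq:normal}
\end{align}
where $p_a$ is the least integer such that $a(p_a)=a_s$ with $s\ge0$. The first two are standard. The third is the following case of the Jacobi identity, with $p=p_a$:
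\[
\sum_{j\ge0}\binom pj(a(j-1)b)(p+k-j)=\sum_{j\ge0}\big(a(p-1-j)b(k+j)+b(k-1-j)a(p+j)\big).
\]

Given $N$, let $\bar v_t$ be the operator on $M_{\le N}$ obtained by applying $v_t$ and discarding the components of energy greater than $N$. Then $\bar v_t=0$ for $|t|>N$. In each product in \eqref{eq:normal}, the intermediate energy is at most the larger of the initial and final energies. Hence \eqref{eq:der} and \eqref{eq:normal} also hold for the truncated modes.

\section{Convergence of Jacobi $n$-point functions}\label{Sec:Conv}

\subsection{A norm on modules}\label{subsec:norm}

Let $V$ satisfy \eqref{eq:C1}, and let $M$ be finitely generated and satisfy \eqref{eq:finite}. Choose $N_0$ such that $M_{\le N_0}$ generates $M$, and a basis $\mathcal B$ of $M_{\le N_0}$ made up of bases of the spaces $M_\mu$. In this subsection, constants may depend on these data and on $(z_0,\tau_0)$, but never on $N$.

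\begin{proposition}\label{prop:norm}
There are constants $C_v$, for homogeneous $v\in V$, with the following property. For each $N\ge\max(N_0,2)$ there is a norm on $M_{\le N}$ such that
\[
\sum_t\|\bar v_t\psi\|\le C_v(N\log N)^{\wt(v)}\|\psi\|\qquad\text{for all }v\text{ and all }\psi\in M_{\le N}.
\]
\end{proposition}

A \emph{letter} is a mode $u_t$ with $u\in S$ and $t<0$. A \emph{word} is an expression
\[
w=u^1_{t_1}\cdots u^k_{t_k}m\qquad(k\ge0,\ m\in\mathcal B),
\]
where the $u^i_{t_i}$ are letters in any order. Its \emph{degree} is $\sum_i\wt(u^i)$, and its energy is that of $m$ plus $\sum_i|t_i|$. Since $S$ is finite, the numbers $|t|$ are bounded away from $0$ on letters. So there are only finitely many words of energy at most $N$, and
\[
H:=1+\max_{u\in S}\sum_{\substack{t\in\Z-\sigma(u)\\-N\le t<0}}\frac1{|t|}=O(\log N).
\]
Let $\lambda\ge N$ be a parameter, to be chosen below, and define
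\[
\cost(u_t):=\frac{\lambda^{\wt(u)}}{H|t|},\qquad\cost(w):=\prod_{i=1}^k\cost(u^i_{t_i}).
\]
For $D\in\N_0$ and $\psi\in M_{\le N}$, let $\|\psi\|_D\in[0,\infty]$ be the infimum of $\sum_w|c_w|\cost(w)$ over all expansions $\psi=\sum_wc_ww$ in words of degree at most $D$ and energy at most $N$. This is subadditive in $\psi$ and nonincreasing in $D$. For a letter $u_t$, the vector $\bar u_tw$ is a word or zero, so
\begin{equation}\label{eq:letter}
\|\bar u_t\psi\|_{D+\wt(u)}\le\cost(u_t)\|\psi\|_D .
\end{equation}

Let $\mathrm P(D)$ be the statement that
\[
\sum_t\|\bar u_t\psi\|_{D'+\wt(u)}\le2\lambda^{\wt(u)}\|\psi\|_{D'}
\]
for all $\psi\in M_{\le N}$, $u\in S$, and $D'\in\N_0$ with $D'+\wt(u)\le D$. We prove it by passing back and forth between generators and arbitrary vectors.

\begin{lemma}\label{lem:all}
There are constants $K_v$, independent of $D$, $N$, and $\lambda$, such that $\mathrm P(D)$ implies
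\begin{equation}\label{eq:all}
\sum_t\|\bar v_t\psi\|_{D'+\wt(v)}\le K_v\lambda^{\wt(v)}\|\psi\|_{D'}
\end{equation}
for all homogeneous $v$ and all $D'\in\N_0$ with $D'+\wt(v)\le D$.
\end{lemma}

\noindent\textbf{Proof.}
We induct on $\wt(v)$. The claim is clear for $\vac$ and for vectors in the span of $S$. By \eqref{eq:C1} it remains to treat $v=L(-1)a$ and $v=a(-1)b$. In the first case the factor in \eqref{eq:der} is $O(\lambda)$, because $|t|\le N\le\lambda$. In the second case, two applications of the induction hypothesis give
\[
\sum_{s,t}\|\bar a_s\bar b_{t-s}\psi\|_{D'+\wt(v)}\le K_a\lambda^{\wt(a)}\sum_t\|\bar b_t\psi\|_{D'+\wt(b)}\le K_aK_b\lambda^{\wt(v)}\|\psi\|_{D'} .
\]
The same bound holds with $a$ and $b$ exchanged. The remaining terms of \eqref{eq:normal} involve finitely many vectors $a(j)b$ of lower weight, with constant coefficients.
\hfill$\Qed$

\begin{lemma}\label{lem:step}
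There is a constant $K\ge1$ such that, for $\lambda=KHN$, the statement $\mathrm P(D)$ holds for every $D$. Moreover, for $u\in S$ and $D'\in\N_0$,
\begin{equation}\label{eq:annih}
\sum_{s\ge0}\|\bar u_s\psi\|_{D'+\wt(u)-1}\le\lambda^{\wt(u)}\|\psi\|_{D'} .
\end{equation}
\end{lemma}

\noindent\textbf{Proof.}
The statement $\mathrm P(0)$ is empty. Assume $\mathrm P(D-1)$, and let $u\in S$ have weight $d$ with $D'+d\le D$. By \eqref{eq:letter} and the definition of $H$, the terms with $t<0$ contribute at most $\lambda^d\|\psi\|_{D'}$ to $\mathrm P(D)$. It therefore suffices to prove \eqref{eq:annih}. For this we may take $\psi$ to be a word $w=y_1\cdots y_km$ of degree at most $D'$ and energy at most $N$, with $\cost(w)$ in place of $\|\psi\|_{D'}$.

Write $y_i=u^i_{t_i}$ and $d_i:=\wt(u^i)$, and let $D_i$ be the degree of $w_i:=y_{i+1}\cdots y_km$. Only $0\le s\le N$ contribute, and for such $s$ we have
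\begin{equation}\label{eq:move}
u_sw=\sum_{i=1}^ky_1\cdots y_{i-1}[u_s,y_i]w_i+y_1\cdots y_ku_sm .
\end{equation}
Expand the commutators by \eqref{eq:comm}. All intermediate vectors then lie in $M_{\le N}$, so every mode may be replaced by its truncation. The coefficient of $(u(j)u^i)_{s+t_i}$ is $O(N^j)$, and $u(j)u^i$ has weight $d+d_i-j-1$. Since $D_i+d+d_i-1\le D-1$, Lemma \ref{lem:all} applies. Using $N\le\lambda$, we obtain
\[
\sum_{0\le s\le N}\big\|[u_s,y_i]w_i\big\|_{D_i+d+d_i-1}\le K_1\lambda^{d+d_i-1}\cost(w_i)=K_1H|t_i|\lambda^{d-1}\cost(y_iw_i).
\]
Here $K_1$ depends only on the finitely many vectors $u(j)u'$ with $u,u'\in S$ and $j\ge0$. Next, $u_sm\in M_{\le N_0}$, so $\sum_{s\ge0}\|u_sm\|_0\le K_2$ for a constant $K_2$.

We now apply the remaining letters in \eqref{eq:move}, using \eqref{eq:letter}. As $\sum_i|t_i|\le N$, this gives
\[
\sum_{s\ge0}\|u_sw\|_{D'+d-1}\le\left(K_1HN\lambda^{d-1}+K_2\right)\cost(w).
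\]
The right side is at most $\lambda^d\cost(w)$ if $K=K_1+K_2+1$.
\hfill$\Qed$
\medskip

\noindent\textbf{Proof of Proposition \ref{prop:norm}.}
Let $F_D\subseteq M$ be the span of all words of degree at most $D$, of any energy. Taking $N$ large in \eqref{eq:all} and \eqref{eq:annih}, we find that
\begin{equation}\label{eq:filt}
v_tF_D\subseteq F_{D+\wt(v)},\qquad u_sF_D\subseteq F_{D+\wt(u)-1}\quad(u\in S,\ s\ge0).
\end{equation}
Thus $\bigcup_DF_D$ is a submodule containing $\mathcal B$, and so equals $M$. It follows that $M_{\le N}$ is spanned by the finitely many words of energy at most $N$. For large $D$, the function $\|\cdot\|_D$ is then independent of $D$. It is a norm, being the quotient of a weighted $\ell^1$-norm on a finite-dimensional space. The claim is now \eqref{eq:all} with $\lambda=KHN$.
\hfill$\Qed$

\begin{corollary}\label{cor:trace}
Let $v^1,\dots,v^n$ be homogeneous and $p:=2\sum_j\wt(v^j)$. There is a constant $C$ with the following property. If $o_{k_j}(v^j)$ maps $M_{\mu_j}$ to $M_{\mu_{j-1}}$ for $1\le j\le n$, where $\mu_0=\mu_n$, then
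\begin{equation}\label{eq:trace}
\left|\tr_{M_{\mu_n}}o_{k_1}(v^1)\cdots o_{k_n}(v^n)\right|\le C\Big(\min_j\dim M_{\mu_j}\Big)\Big(1+\max_j|\mu_j|\Big)^p .
\end{equation}
\end{corollary}

\noindent\textbf{Proof.}
We can choose $N=O(1+\max_j|\mu_j|)$ such that every $M_{\mu_j}$ lies in $M_{\le N}$. By cyclicity, the trace may be computed on any one of these spaces. There it is the trace of a product of truncated modes. Each eigenvalue of this product is bounded by its operator norm, which is $O(N^p)$ by Proposition \ref{prop:norm}.
\hfill$\Qed$

\subsection{Absolute convergence}\label{subsec:abs}

We turn to the proof of Theorem \ref{thm:main}. We may assume that $\D_M$ is nonempty, so that Corollary \ref{cor:trace} is available. We may also assume that the $v^j$ are homogeneous of total charge zero. From now on, the hypotheses on $V$ and $M$ enter only through \eqref{eq:trace}.

The function $\sum_\mu\dim M_\mu|q^h\zeta^r|$ is convex and finite on the open set $\D_M$, hence locally bounded. Evaluate it at the eight points $(z+\delta,\tau)$ and $(z,\tau+\delta)$, where $\delta\in\{\pm\varepsilon,\pm i\varepsilon\}$. This shows that near each point of $\D_M$ the sum $\sum_\mu\dim M_\mu|q^h\zeta^r|e^{\varepsilon|\mu|}$ is bounded for some $\varepsilon>0$. Consequently
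\begin{equation}\label{eq:moment}
\sum_\mu\dim M_\mu\,|q^h\zeta^r|\,(1+|\mu|)^p
\end{equation}
converges locally uniformly on $\D_M$.

Consider a term of \eqref{eq:series}. Let $\mu_j=(h_j,r_j)$ be as in Corollary \ref{cor:trace}, with $\mu_n=\mu$, so that $k_j=h_j-h_{j-1}$. Set
\[
y_j:=x_j-x_{j+1}\quad(j<n),\qquad y_n:=x_n-x_1-\tpi\tau .
\]
Then $\sum_jy_j=-\tpi\tau$, and the inequalities in \eqref{eq:chamber} say that $\re y_j>0$ for all $j$. Choose an index $l$ for which $\re h_l$ is minimal, and put $\nu_j:=h_j-h_l\in\N_0$. We have
\[
e^{-\sum_jk_jx_j}q^{h_n}\zeta^{r_n}=e^{-\sum_jh_jy_j}\zeta^{r_n}=q^{h_l}\zeta^{r_l}\,\zeta^{r_n-r_l}\,e^{-\sum_j\nu_jy_j}.
\]
The differences $r_j-r_l$ depend only on $j$, $l$, and the charges of $v^1,\dots,v^n$. In particular, the term is determined by $l$, $\mu_l$, and $\nu_1,\dots,\nu_n$. By \eqref{eq:trace}, its absolute value is at most a locally bounded multiple of
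\[
\dim M_{\mu_l}\,\big|q^{h_l}\zeta^{r_l}\big|\,(1+|\mu_l|)^p\prod_{j=1}^n(1+\nu_j)^pe^{-\nu_j\re y_j}.
\]
Summing over $l$, $\mu_l$, and the $\nu_j$, and using \eqref{eq:moment}, we obtain absolute and locally uniform convergence on \eqref{eq:chamber}.

\subsection{Meromorphic continuation}\label{subsec:mero}

Abbreviate the $n$-point function by $Z(x)$. Choose an even $\ell$ which bounds the order of locality of all pairs $v^j,v^k$, and set
\[
\Delta(x):=\prod_{j<k}\left(e^{(x_j-x_k)/2}-e^{-(x_j-x_k)/2}\right)^\ell .
\]
By locality, the Laurent series $\Delta Z$ in $e^{x_1},\dots,e^{x_n}$ does not depend on the order of the vertex operators. It therefore converges on each of the $n!$ regions obtained from \eqref{eq:chamber} by permuting the $x_j$. The domain of absolute convergence of a Laurent series is convex in $\re x$. Hence $\Delta Z$ converges absolutely and locally uniformly on
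\[
\Omega:=\left\{(x,z,\tau)\in\C^n\times\D_M:\ |\re(x_j-x_k)|<2\pi\im\tau\text{ for all }j,k\right\}.
\]
Now define
\[
\Theta(y):=\left(e^{y/2}-e^{-y/2}\right)\prod_{m\ge1}(1-q^me^y)(1-q^me^{-y}),
\]
which satisfies $\Theta(y+\tpi\tau)=-q^{-\half}e^{-y}\Theta(y)$ and vanishes exactly on $\tpi(\Z\tau+\Z)$. The function $G:=Z\prod_{j<k}\Theta(x_j-x_k)^\ell$ is holomorphic on $\Omega$ and has period $\tpi$ in each $x_j$. It is thus given by a Laurent series there.

Place the operator of $v^j$ first and move it once around the trace. With $\mathbf e_j$ the $j$th unit vector, this gives
\[
G(x+\tpi\tau\mathbf e_j)=\zeta^{-\alpha(v^j)}q^{-\frac{\ell(n-1)}2}e^{-\ell\sum_k(x_j-x_k)}G(x)
\]
on one of the $n!$ regions, and hence as an identity of Laurent series. The domain of absolute and locally uniform convergence of the Laurent series of $G$ is therefore invariant under $x\mapsto x\pm\tpi\tau\mathbf e_j$. The translates of $\Omega$ cover $\C^n\times\D_M$, so $G$ is holomorphic on this set. This completes the proof of Theorem \ref{thm:main}.
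\hfill$\Qed$

\begin{remark}\label{rem:general}
\normalfont
Theorem \ref{thm:main} holds for every vertex operator superalgebra $V=\bigoplus_{k\in\half\Z}V_k$ satisfying \eqref{eq:C1}, where $\dim V_k<\infty$ and $V_k=0$ for $k\ll0$. Take $S$ to be a basis of $V_{\le n_0}$, and replace $\wt(v)$ in degrees and costs by $d(v):=\max(\wt(v),\half)$. Lemma \ref{lem:all} is unchanged. In Lemma \ref{lem:step} we have $d(u(j)u')\le d(u)+d(u')-\half$, and $j$ is bounded by some $j_0$. The induction then runs in steps of $\half$, with $\lambda=(KHN^{j_0+1})^2$. This gives \eqref{eq:trace} with a larger $p$. The rest of the proof changes only by signs and half-integral mode indices.
\end{remark}

\section{The domain of the partition function}\label{Sec:Domain}

\subsection{Nilpotent elements}

The algebra $R_V=V/C_2(V)$ has product $a(-1)b$, and $C_2(V)$ is spanned by the vectors $(L(-1)a)(-1)b$. Let $S'\subseteq S$ consist of the vectors whose image in $R_V$ is not nilpotent. The next proof adapts the usual comparison of $\gr V$ with the jet algebra of $R_V$ (see \cite{Ara}).

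\begin{proposition}\label{prop:cone}
Let $V$ satisfy \eqref{eq:C1} and let $(z,\tau)\in\C\times\HH$.
\begin{enumerate}[label=\normalfont(\roman*),itemsep=0pt]
\item If $\im(\tau+\alpha(u)z)>0$ for all $u\in S'$, then $(z,\tau)\in\D_M$ for every finitely generated ordinary module $M$.
\item If $\im(\wt(u)\tau+\alpha(u)z)>0$ for all $u\in S'$, then $(z,\tau)\in\D_V$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof.}
We use Section \ref{subsec:norm} with $(z_0,\tau_0)=(0,i)$, so that $v_t=o_t(v)$. By \eqref{eq:filt}, the mode $v_t$ induces an operator $\hat v_t$ of degree $\wt(v)$ on $\gr M:=\bigoplus_DF_D/F_{D-1}$. By \eqref{eq:comm} these operators generate a commutative algebra $A$. Equations \eqref{eq:der} and \eqref{eq:normal} show that the modes of $L(-1)a$ induce zero, and that $(a(-1)b)_t$ induces $\sum_s\hat a_s\hat b_{t-s}$.

By \eqref{eq:filt} we have $\hat u_t=0$ for $u\in S$ and $t\ge0$. By \eqref{eq:C1} and induction, the same holds for all vectors of positive weight. Hence $v\mapsto\sum_{k\ge0}\hat v_{-k}x^k$ defines an algebra homomorphism $R_V\to A[[x]]$. The coefficients of a nilpotent power series are nilpotent. So $\hat u_{-k}$ is nilpotent for all $u\in S\setminus S'$ and $k\ge1$.

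The space $\gr M$ is spanned by monomials in the commuting operators $\hat u_{-k}$ applied to $\mathcal B$. It follows that
\[
\sum_\mu\dim M_\mu|q^h\zeta^r|\le\Bigg(\sum_{E(\mu)\le N_0}\dim M_\mu|q^h\zeta^r|\Bigg)\prod_{u\in S}\prod_{k\ge1}\ \sum_{\substack{j\ge0\\ \hat u_{-k}^j\ne0}}\big|q^k\zeta^{\alpha(u)}\big|^j .
\]
Since $\sum_k|q^k\zeta^{\alpha(u)}|<\infty$, the product converges provided that $|q^k\zeta^{\alpha(u)}|<1$ whenever $\hat u_{-k}$ is not nilpotent. The condition in (i) ensures this and is open, which proves (i).

For $M=V$ take $\mathcal B=\{\vac\}$. If $k<\wt(u)$, then $u_{-k}\vac=0$. As $\gr V=A\vac$ and $A$ is commutative, we get $\hat u_{-k}=0$. This proves (ii).
\hfill$\Qed$
\medskip

\noindent\textbf{Proof of Theorem \ref{thm:domain}.}
The set described in the theorem lies in $\D_V$ by Proposition \ref{prop:cone} (ii). Conversely, suppose that $R_V$ has a non-nilpotent element of weight $k>0$ and charge $\alpha$. Its powers show that $V_{(jk,j\alpha)}\ne0$ for all $j\in\N$. The partition function can then converge absolutely only if $|q^k\zeta^\alpha|<1$. This determines $\D_V$, and the equivalence of (i) and (ii) follows. If (ii) holds, then $\alpha(u)=0$ for all $u\in S'$, and (iii) follows from Proposition \ref{prop:cone} (i) and Theorem \ref{thm:main}. Finally, (iii) implies (i) on taking $M=V$ and all $v^j=\vac$.
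\hfill$\Qed$

\subsection{Examples}

\subsubsection{Example 1: The universal affine VOA of $\widehat{\mathfrak{sl}}_2$}

Let $V$ be the universal affine VOA of $\mathfrak{sl}_2=\langle e,h,f\rangle$ at a noncritical level, and let $J=h$. Then $R_V=\C[e,h,f]$, so $\D_V$ is given by $2|\im z|<\im\tau$. The partition function has poles on the boundary, at $2z=\pm\tau$.

The vector $e(-1)^N\vac$ is annihilated by $h(n)$ for $n>0$. It is therefore an eigenvector of $o(h(-1)^d\vac)$ with eigenvalue $(2N)^d$. Thus the power of $N$ in Proposition \ref{prop:norm} is best possible.

\subsubsection{Example 2: A module which is not finitely generated}

Let $V$ be the rank two Heisenberg VOA generated by $a$ and $b$, with $\langle a,b\rangle=1$ and $\langle a,a\rangle=\langle b,b\rangle=0$, and let $J=b$. For $k\in\N$ take the Fock module with $a(0)=k!$ and $b(0)=k/k!$, which has lowest weight $k$. The direct sum $M$ of these modules is ordinary, and $\D_M=\C\times\HH$. However,
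\[
\tr_Mo(a)\zeta^{J(0)}q^{L(0)}=\prod_{m\ge1}(1-q^m)^{-2}\sum_{k\ge1}k!\,\zeta^{k/k!}q^k
\]
diverges everywhere.

\subsubsection{Example 3: A finitely generated VOA with a divergent $1$-point function}

Nilpotent extensions are a known source of VOAs without finite strong generating sets (see, for example, \cite[Example 7.8]{VW}). We use one in which infinitely many modules occur in the product of two fixed vectors.
\medskip

\noindent\textbf{Proof of Theorem \ref{thm:counter}.}
For $k\ge4$, let $L_k'$ and $L_k''$ be the nondegenerate even lattices with bases $\beta',\gamma'$ and $\beta'',\gamma''$ and Gram matrices
\[
\begin{pmatrix}2&k!\\k!&2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}2&k-k!\\k-k!&2\end{pmatrix}.
\]
The lattice vertex algebra of $L_k'\oplus L_k''$ has conformal vector $\omega'+\omega''$, where $\omega'$ and $\omega''$ are commuting Virasoro vectors of central charge $2$. Put $\beta:=\beta'+\beta''$ and $\gamma:=\gamma'+\gamma''$, so that $\langle\beta,\beta\rangle=\langle\gamma,\gamma\rangle=4$ and $\langle\beta,\gamma\rangle=k$.

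Let $A_k$ be the quotient of the subalgebra $\bigoplus_{i,j\ge0}M(1)\otimes e^{i\beta+j\gamma}$ by the ideal of terms with $i\ge2$ or $j\ge2$. It is the sum of four Fock spaces, of degrees $(i,j)=(0,0),(1,0),(0,1),(1,1)$ and lowest weights $0,2,2,k+4$. On these, the eigenvalues of $o(\omega')$ lie in $\N_0$, $1+\N_0$, $1+\N_0$, and $2+k!+\N_0$, respectively.

The graded product $\bigoplus_{n\ge0}\prod_k(A_k)_n$ is a vertex algebra, since the orders of locality are bounded in terms of the weights. Let $V$ be its subalgebra generated by the four diagonal vectors $\omega'$, $\omega''$, $a:=(e^\beta)_k$, and $b:=(e^\gamma)_k$. It is graded by $(i,j)$. The part of degree $(0,0)$ is generated by $\omega'$ and $\omega''$. By skew-symmetry, the parts of degree $(1,0)$ and $(0,1)$ are generated over it by $a$ and $b$, so each is a quotient of a tensor product of two Virasoro Verma modules. The part of degree $(1,1)$ lies in the direct sum over $k$ of the Fock spaces of lowest weight $k+4$. Hence, coefficientwise,
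\[
\sum_n\dim V_n\,q^n\le\Big(1+2q^2+\sum_{k\ge4}q^{k+4}\Big)\prod_{m\ge1}(1-q^m)^{-4}.
\]
Thus $V$ is a VOA of CFT-type, and with $J=0$ we have $\D_V=\C\times\HH$.

The vector $a(-k-1)b\in V_{k+4}$ has component $\pm e^{\beta+\gamma}$ in $A_k$. So $2+k!$ is an eigenvalue of $o(\omega')$ on $V_{k+4}$. All eigenvalues of $o(\omega')$ are nonnegative, and therefore $\tr_{V_{k+4}}o(\omega')\ge k!$. The $1$-point function of $\omega'$ diverges for every $q\ne0$.
\hfill$\Qed$
\medskip

An example with $J\neq0$ is obtained by tensoring $V$ with a lattice VOA.

\section{Unitary VOAs}\label{Sec:Unitary}

\subsection{Two seminorms}

Let $V$ be a simple unitary VOA satisfying \eqref{eq:C1}. We refer to \cite{CKLW,DL} for the following facts. There is an antilinear involution $v\mapsto v^*$, preserving each $V_{\le d}$, such that $o_{-t}(v^*)$ is adjoint to $o_t(v)$ on every unitary module. Here $o_t$ is extended linearly. The vectors $L(-1)^jv$ with $v$ quasi-primary and Hermitian (that is, $v^*=v$) span $V$. Unitary ordinary modules are orthogonal sums of irreducible ones, and $L(0)\ge0$ on them.

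In this section the energy is $L(0)$ and $v_t=o_t(v)$. We now let $S$ be a Hermitian basis of the quasi-primary vectors of weights $1,\dots,n_0$. Every vector of weight $d\ge1$ is then a linear combination of elements of $S$ and of vectors $L(-1)a$ and $a(-1)b$, where $a$ and $b$ have positive weight. We fix an irreducible unitary module $M$. The notation $\ll$ indicates a bound whose constant depends on neither $M$ nor $N$.

For $N\ge1$, with suprema over unit vectors $\psi\in M_{\le N}$, define
\[
A_N(v):=\sup_\psi\|v_0\psi\|,\qquad B_N(v):=\sup_\psi\Big(\sum_{t\ge0}\|v_t\psi\|^2\Big)^{\half}.
\]
Let $\lambda(N)$ be the least number $\lambda\ge N$ such that, for $u\in S$,
\begin{equation}\label{eq:lambda}
NB_N(u)^2\le\lambda^{2\wt(u)},\qquad\text{and}\qquad NA_N(u)\le\lambda^{\wt(u)}\ \text{ if }\wt(u)\ge2 .
\end{equation}
We have $A_N(u)\le B_N(u)$, and $B_N(u)^2$ is an eigenvalue of $\sum_{0\le t\le N}\bar u_{-t}\bar u_t$. So Proposition \ref{prop:norm} (with $J=0$) shows that $\lambda(N)$ grows at most polynomially in $N$. Our goal is to prove that $\lambda(N)\ll N$.

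\begin{lemma}\label{lem:AB}
For $v\in V_{\le d}$ we have
\[
B_N(v)\ll N^{-\half}\lambda(N)^d\quad\text{if }d\ge1,\qquad A_N(v)\ll N^{-1}\lambda(N)^d\quad\text{if }d\ge2 .
\]
\end{lemma}

\noindent\textbf{Proof.}
Write $\lambda=\lambda(N)$ and induct on $d$. For $v\in V_{\le1}$, \eqref{eq:lambda} gives $A_N(v)\le B_N(v)\ll N^{-\half}\lambda\le N^{-1}\lambda^2$. So for $d\ge2$ we may assume both bounds for vectors in $V_{\le d-1}$. They hold for elements of $S$ by definition, and for $L(-1)a$ by \eqref{eq:der}.

It remains to treat $v=a(-1)b$ of weight $d$, and we may ignore the last sum in \eqref{eq:normal}. For $|x|=1$, define
\[
a^-(x):=\sum_{t\ge0}\bar a_tx^t,\qquad a^+(x):=\sum_{t<0}\bar a_tx^t,
\]
and similarly $b^\pm(x)$. By the Cauchy--Schwarz inequality, $\|a^-(x)\|\le(N+1)^{\half}B_N(a)\ll\lambda^{\wt(a)}$. Taking adjoints gives $\|a^+(x)\|\le N^{\half}B_N(a^*)\ll\lambda^{\wt(a)}$. For $t\ge0$, the first two sums in \eqref{eq:normal}, applied to $\psi\in M_{\le N}$, form the coefficient of $x^t$ in
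\[
a^+(x)b^-(x)\psi+\left(b^+(x)+b^-(x)\right)a^-(x)\psi .
\]
By Parseval's identity, their contribution to $B_N(v)$ is
\[
\ll\lambda^{\wt(a)}B_N(b)+\lambda^{\wt(b)}B_N(a)\ll N^{-\half}\lambda^d .
\]
For $t=0$, pair the same two sums with a unit vector of $M_{\le N}$ and apply the Cauchy--Schwarz inequality. Their contribution to $A_N(v)$ is at most $B_N(a^*)B_N(b)+B_N(b^*)B_N(a)\ll N^{-1}\lambda^d$.
\hfill$\Qed$
\medskip

Taking adjoints for the modes with $t<0$, we see in particular that every vertex operator satisfies polynomial energy bounds on $M$.

\subsection{Optimal energy bounds}

The next lemma improves the factor $N^{-1}\lambda^d$ in Lemma \ref{lem:AB} to essentially $\lambda^{d-1}$. The recursion in its proof goes back to Buchholz and Schulz-Mirbach \cite{BS}. The use of covariance to pass from one mode to another is taken from \cite{CTW}.

\begin{lemma}\label{lem:gain}
Suppose that $\lambda(N)\le\Lambda N^p$ for all $N\ge1$, where $\Lambda\ge1$ and $1\le p\le p_0$. For $v\in V_{\le d}$ with $d\ge2$, we have
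\[
A_N(v)\ll(\Lambda N^p)^{d-1},
\]
with a constant depending only on $v$, $d$, and $p_0$.
\end{lemma}

\noindent\textbf{Proof.}
Vectors in $V_{\le1}$ are covered by Lemma \ref{lem:AB}. By \eqref{eq:der} we may thus assume that $v$ is Hermitian and quasi-primary of weight $d\ge2$. Skew-symmetry gives $v(0)v\in L(-1)V_{2d-2}$. So \eqref{eq:comm} and \eqref{eq:der} show that $[v_1,v_{-1}]=w_0$ for some $w\in V_{\le2d-2}$, and hence
\[
\|v_{-1}\psi\|^2=\|v_1\psi\|^2+\langle\psi,w_0\psi\rangle .
\]
Let $\kappa(h)$ be the squared norm of $v_{-1}$ on the $L(0)$-eigenspace of eigenvalue $h$, or $0$ if that space vanishes. The squared norm of $v_1$ on this space is $\kappa(h-1)$. For $h\le N$ we get $\kappa(h)\le\kappa(h-1)+A_N(w)$. Therefore $\kappa(h)\le(N+1)A_N(w)\ll\lambda(N)^{2d-2}$ by Lemma \ref{lem:AB}. Since distinct eigenspaces have orthogonal images,
\begin{equation}\label{eq:v1}
\|v_1\psi\|\ll\Lambda^{d-1}\big\|(1+L(0))^k\psi\big\|,\qquad k:=p(d-1).
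\end{equation}

The operators $L(0),L(\pm1)$ integrate to a unitary representation $U$ of the universal cover of $\mathrm{PSL}_2(\R)$ on the completion of $M$. For each group element $g$ and every smooth vector $\psi$, we have
\begin{equation}\label{eq:sobolev}
\big\|(1+L(0))^kU(g)\psi\big\|\ll\big\|(1+L(0))^k\psi\big\| ,
\end{equation}
with a constant depending only on $g$ and an upper bound for $k$. For integral $k$, this holds because $U(g)^{-1}L(0)U(g)$ is a fixed linear combination of $L(0)$ and $L(\pm1)$, and $\|L(\pm1)\psi\|\le\|(1+L(0))\psi\|$. For real $k$ it follows by interpolation.

As $v$ is quasi-primary and energy-bounded on $M$, the modes $v_t$ with $|t|<d$ transform under conjugation by $U$ according to the irreducible representation of dimension $2d-1$ (see \cite[Section 2.3]{CTW}). By irreducibility there are finitely many scalars $c_i$ and group elements $g_i$, depending only on $d$, such that
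\[
v_0=\sum_ic_iU(g_i)^{-1}v_1U(g_i)
\]
on smooth vectors. By \eqref{eq:sobolev}, the bound \eqref{eq:v1} then holds for $v_0$ as well.
\hfill$\Qed$
\medskip

\noindent\textbf{Proof of Theorem \ref{thm:unitary}.}
Set $\Lambda(p):=\sup_{N\ge1}\lambda(N)N^{-p}\ge1$. This is nonincreasing in $p$, and finite for large $p$. Suppose that $\Lambda=\Lambda(p)<\infty$ with $1\le p\le p_0$, and let $u\in S$ have weight $d$. Taking $a=b=u$ and $t=0$ in \eqref{eq:normal} gives
\[
u_0^2+2\sum_{s>0}u_{-s}u_s=w_0\qquad\text{for some }w\in V_{\le2d}.
\]
Hence $B_N(u)^2\le A_N(w)$, and Lemma \ref{lem:gain} yields
\[
NB_N(u)^2\ll N(\Lambda N^p)^{2d-1},\qquad NA_N(u)\ll N(\Lambda N^p)^{d-1}\ \text{ if }d\ge2 .
\]
Compare this with \eqref{eq:lambda}. Since $\Lambda N^p\ge N$, we find that $\lambda(N)\ll N^{1-\theta}(\Lambda N^p)^\theta$, where $\theta:=1-\frac1{2n_0}$. In other words,
\begin{equation}\label{eq:boot}
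\Lambda\big(1+\theta(p-1)\big)\le C\Lambda(p)^\theta,
\end{equation}
where $C$ depends only on $V$ and $p_0$.

Iterating \eqref{eq:boot} shows that $\Lambda(p)<\infty$ for every $p>1$. Now take $p_0=2$. For $1<p\le2$, monotonicity and \eqref{eq:boot} give $\Lambda(p)\le C\Lambda(p)^\theta$, so $\Lambda(p)\le C^{2n_0}$. Letting $p\to1$, we obtain $\lambda(N)\le C^{2n_0}N$, with a constant independent of $M$. Lemma \ref{lem:gain} with $p=1$ now proves (i), first for irreducible modules and then for their orthogonal sums.

In the same way, Lemma \ref{lem:AB} gives $\|\bar v_t\|\ll N^{\wt(v)-\half}$ for all $t$ and all $v$ of positive weight, on every unitary ordinary module $M$. This implies \eqref{eq:trace}. For $v=J$ it shows that $|r|\ll(1+h)^{\half}$ whenever $M_{(h,r)}\ne0$. So $\D_M=\C\times\HH$ if $\tr_Mq^{L(0)}$ converges on $\HH$. Sections \ref{subsec:abs} and \ref{subsec:mero} then prove (ii).
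\hfill$\Qed$

\subsection{Strong locality}

Recall from \cite{CKLW} that a simple unitary VOA is \emph{strongly local} if it satisfies polynomial energy bounds, and the von Neumann algebras generated by its smeared fields in disjoint intervals commute. These algebras then form a conformal net. We need three known results.
\begin{enumerate}[label=\normalfont(\alph*),itemsep=0pt]
\item For an energy-bounded VOA, it suffices to check this commutation for a generating set of quasi-primary vectors \cite[Theorem 8.1]{CKLW}.
\item The commutation holds for any two relatively local Hermitian primary fields of weights greater than $1$ which satisfy the bound of Theorem \ref{thm:unitary} (i) \cite[Section 3]{CTW}.
\item A Hermitian field with linear energy bounds, smeared with a real function, generates a unitary group which preserves the smooth vectors of $L(0)$ and acts smoothly on them \cite[Section 2]{TL}.
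\end{enumerate}

\begin{corollary}\label{cor:local}
Every finitely strongly generated simple unitary VOA is strongly local.
\end{corollary}

\noindent\textbf{Proof.}
We have seen that $V$ is energy-bounded. As a unitary Virasoro module, $V$ is a direct sum of lowest weight modules. It is therefore generated by the Virasoro vector $\omega$ and the Hermitian primary vectors, and by (a) it suffices to consider pairs of these. If both are primary of weight greater than $1$, we apply Theorem \ref{thm:unitary} (i) and (b). Otherwise one of them is $\omega$ or has weight at most $1$, and so satisfies linear energy bounds. Smear the two fields with real functions of disjoint support, to obtain $X$ and $X'$, with $X$ the linearly bounded one. By locality they commute on smooth vectors. By (c) and differentiation, $e^{isX}X'e^{-isX}=X'$ on smooth vectors for all $s\in\R$. These vectors form a core for $X'$, so the von Neumann algebras generated by $X$ and $X'$ commute.
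\hfill$\Qed$

\end{document}
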